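\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fo}{\mathfrak o}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cocompact arithmetic monodromy]
{Cocompact arithmetic monodromy groups of a hypergeometric system in $m$ variables}
\author{Claude}
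\date{Autonomous unpublished manuscript}
\keywords{Hypergeometric system, monodromy group, arithmetic group, reflection group}
\subjclass[2020]{33C65, 32S40, 22E40, 11E57}

\begin{document}
\maketitle

\begin{abstract}
We prove that the monodromy group of Lauricella's system $F_C$ is arithmetic for an explicit set of rational parameters. In every number $m\ge3$ of variables this set contains parameters for which the group is a cocompact lattice in a product of orthogonal groups of higher rank. Every real abelian field is contained in the field of definition of such a lattice. These groups contain no nontrivial unipotent elements, so the usual arithmeticity criteria do not apply. We give a criterion for reflection groups which uses no unipotent elements. It passes from a small arithmetic block to the whole group, and it can enlarge the field of definition as well as the dimension.
\end{abstract}

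\tableofcontents

\section{Introduction}

\subsection{Introduction and main results}
Let $m\ge 3$ be an integer and let $a,b,c_1,\dots,c_m$ be rational numbers. Lauricella's series
$$
F_C(a,b,c;x)=\sum_{n\in\mathbb N^m}
\frac{(a,|n|)\,(b,|n|)}{\prod_{k=1}^m (c_k,n_k)\,n_k!}\,x_1^{n_1}\cdots x_m^{n_m}
$$
is annihilated by a system of rank $2^m$. This is the case $p=2$ of the system $\mathcal F_C^{p,m}$ studied by Kaneko, Matsumoto, Ohara and Terasoma \cite{KMOT}. For $I\subset\{1,\dots,m\}$ put $c_I=\sum_{k\in I}c_k$, and assume
\begin{equation}\label{eq:nonint}
c_k,\quad a-c_I,\quad b-c_I\ \notin\Z\qquad\text{for all $k$ and $I$.}
\end{equation}
The main theorem of \cite{KMOT} specializes to the following statement, which for $p=2$ was proved by Goto and by Matsumoto.

\begin{fact}[\cite{Go}, \cite{Mat}]\label{fact:mono}
Put
$$
h_I=(-1)^{|I|}\sin\pi(a-c_I)\sin\pi(b-c_I),\qquad
\lambda=(-1)^{m-1}e^{2\pi i(c_1+\dots+c_m-a-b)},
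$$
and suppose $\lambda\neq1$. The monodromy group is generated by the following maps $M_0,\dots,M_m$ of the space of vectors $y=(y_I)_I$. For $k\geq1$, the map $M_k$ multiplies $y_I$ by $e^{-2\pi ic_k}$ if $k\in I$, and by $1$ otherwise. Moreover
$$
M_0:\ y\longmapsto y-(1-\lambda)\,\frac{\sum_I h_Iy_I}{\sum_I h_I}\,(1,\dots,1).
$$
\end{fact}

We ask which group these matrices generate: is it arithmetic, or is it thin in the sense of \cite{Sa}? The matrices depend only on the parameters modulo $\Z$. We consider the orthogonal case
\begin{equation}\label{eq:orth}
\begin{gathered}
0<c_k<1,\quad c_k\neq\tfrac12,\quad a+b=c_1+\dots+c_m-\tfrac m2,\\
m\text{ is even or }a-b\in\tfrac12+\Z ,
\end{gathered}
\end{equation}
in which $\lambda=-1$. Set $\tau_0=2\cos\pi(a-b)$, $\tau_k=2\cos\pi c_k$, and
$$
F_j=\Q(\tau_1^2,\dots,\tau_j^2)\quad(2\le j<m),\qquad
F_m=\Q(\tau_1^2,\dots,\tau_m^2,\ \tau_0\tau_1\cdots\tau_m).
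$$
We shall see that a subgroup $\Gamma$ of finite index in the monodromy group preserves a lattice $L$ in a quadratic space $V$ of dimension $2^m$ over the totally real field $F_m$.

\begin{theorem}[Main Theorem]\label{th:main}
Assume \eqref{eq:nonint}, \eqref{eq:orth} and the following two conditions.
\begin{enumerate}
\item[(i)] The number $c_2$ has denominator $7$, and either $c_1\equiv\pm c_2\bmod\Z$ or $c_1$ has denominator $3$.
\item[(ii)] For each $j$ with $2\le j<m$ and $F_{j+1}\neq F_j$, we have $[F_{j+1}:F_j]\le 2^{j-4}$, and no sum $\pm c_1\pm\dots\pm c_j$ lies in $\frac{j+1}2+\Z$.
\end{enumerate}
Then $\Gamma$ has finite index in $O(L)$.
\end{theorem}

\begin{cor}\label{cor:cocompact}
Let $m\geq3$, and put
$$
c_k=\tfrac37\ \ (k\le5),\qquad c_k=\tfrac12-\tfrac{2^{5-k}}{14}\ \ (k>5),\qquad
2a=\textstyle\sum_kc_k-\frac{m+1}2,\qquad b=a+\tfrac12 .
$$
Then $\Gamma$ is an irreducible cocompact lattice in the product of the noncompact real forms $O(V_s)$, where $s$ runs over the real places of $F_m$. One of these factors has real rank at least $2^{m-2}$. For $m\ge5$ we have $[F_m:\Q]=3\cdot2^{m-5}$.

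For any real abelian number field and all large $m$, we can change $c_m$ (and hence $a,b$) so that $\Gamma$ remains such a lattice and $F_m$ contains the given field.
\end{cor}

For example, the monodromy group of $F_C(\frac17,\frac9{14},(\frac37,\frac37,\frac37);x)$ is, up to finite index, an irreducible cocompact lattice in $O(6,2)\times O(6,2)$.

These results come from a general criterion. Its terminology is fixed in \S\ref{ss:notation}.

\begin{theorem}\label{th:crit}
Let $V$ be a nondegenerate quadratic space over a totally real number field $F$. Let $\Gamma\subset O(V)$ be an absolutely irreducible group which is generated by reflections, preserves a lattice, and whose traces generate $F$. Let $K\subset F$ be a subfield with $[F:K]=d$. Let $W\subset V$ be a $K$-subspace on which the form is $K$-valued and nondegenerate, with $FW\neq V$. Suppose that $\Gamma$ contains a congruence group of $W$, and that at some real place of $K$ the index of $W$ is at least
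$$2\quad\text{if }d=1,\qquad\qquad 4d\quad\text{if }d>1.$$
Then $\Gamma$ contains a congruence group of $V$.
\end{theorem}

We now describe the earlier work. In one variable, Beukers and Heckman \cite{BH} determined the Zariski closure of the monodromy group. Both thin groups \cite{BT}, \cite{FMS} and arithmetic groups \cite{SV}, \cite{BDN} occur; see \cite{RTTW} for recent progress. The Zariski closure for $F_C$ was studied by Goto and Koike \cite{GK}.

Arithmeticity of such groups has been proved in two ways. One is uniformization, as in \cite{DM}, which needs the period map to be dominant. The other is to find enough unipotent elements, as in \cite{Eb}, \cite{SV}, \cite{Ve}, \cite{BDN}, which needs the lattice to be non-cocompact. Neither applies to Corollary \ref{cor:cocompact}. In the example above there are three variables, the symmetric domain has dimension twelve, and there is no nontrivial unipotent element. To our knowledge, these are the first hypergeometric monodromy groups shown to be cocompact lattices in groups with simple factors of higher rank.

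The case $d=1$ of Theorem \ref{th:crit} is related to a question of Nori: must a Zariski dense discrete group which contains a lattice of a higher rank subgroup be a lattice? See \cite{CV} for positive cases and \cite{DGK} for counterexamples. Corollary \ref{cor:nori} gives a positive answer for stabilizers of hyperplanes in arithmetic orthogonal groups, including the cocompact ones.

\subsection{Outline of this paper}
\subsubsection{Enlarging the dimension}
In \S\ref{sec:two} we show that congruence groups of two hyperplanes generate a congruence group of the whole space. We move a vector alternately by the two groups, using strong approximation. This device comes from Kneser's work on the congruence subgroup problem \cite{Kn2} and from Erovenko and Rapinchuk \cite{ER}. For isotropic Hermitian forms, an induction over hyperplanes is used in \cite{Ve}.

\subsubsection{Enlarging the field}
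In \S\ref{sec:field} we regard a vector over $F$ as a $d$-tuple of vectors over $K$. The congruence group of $W$ preserves the Gram matrix of this tuple. A reflection changes the Gram matrix by an expression which, for a fixed reflection coefficient, is linear in quantities that we can prescribe. This linearity takes over the role of unipotent elements.

\subsubsection{The hypergeometric system}
In \S\ref{sec:hg} we compute the inner products of the vanishing cycles. Four of them span a quaternion algebra, on which their reflections act through a product of two triangle groups. This is a counterpart of Bailey's product formula for Appell's $F_4$. It provides the first arithmetic block, and Theorem \ref{th:crit} is then applied repeatedly.

\begin{remark}
We do not classify the arithmetic parameters. Condition (i) serves only to provide the first block, and we make no claim when (i) or (ii) fails. The unitary case and the systems with $p\ge3$ are not treated.
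\end{remark}

\subsection{Notations}\label{ss:notation}
The bilinear form of a quadratic space is written $(x,y)$, and $q(x)=(x,x)$. The reflection in $v$ is $R_v$, and $v$ is a \emph{root} of any group containing $R_v$. A \emph{frame} is a tuple of vectors with nonsingular Gram matrix. The \emph{index} at a real place of signature $(r_+,r_-)$ is $\min(r_+,r_-)$. The spinor norm is $\theta$.

A \emph{congruence group of $U$} is the group of rational points in a compact open subgroup of the finite adelic points of $\Spin(U)$. We use the same name for its image in $SO(U)$, which acts trivially on $U^\perp$ in any larger space. This image is commensurable with the stabilizer of any lattice in $U$.

Places are denoted by $s$, and finite places also by $\fp$, with valuation ring $\fo_\fp$. One real place $s_0$ is distinguished, and $\A$ is the ring of adeles without the component at $s_0$. A tuple in a lattice $M_\fp$ is \emph{primitive} if it is linearly independent modulo $\fp$.

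\section{Groups generated by stabilizers of two hyperplanes}\label{sec:two}

\subsection{Approximation of frames}
We use the theorems of Witt and Hasse--Minkowski, and the following standard results; see \cite{OM} and \cite{Kn3}.

\begin{fact}\label{fact:qf}
Let $U$ be a nondegenerate quadratic space over a totally real field $F$.
\begin{enumerate}
\item If $\dim U\ge3$ and $U$ is indefinite at $s_0$, then $\Spin(U)(F)$ is dense in $\Spin(U)(\A)$.
\item If $\dim U\geq3$, then $\theta(SO(U_\fp))=F_\fp^\times$, and $\theta(SO(U))$ consists of the elements which are positive wherever $U$ is definite. If $\dim U=2$, the local spinor norms are the local norms from $F(\sqrt{-\det U})$.
\item Let $\fp$ be odd and let $M_\fp$ be unimodular of rank $n\ge2$. Then $\theta(SO(M_\fp))$ is the group of units modulo squares, and $M_\fp$ contains an orthogonal sum of $\lfloor(n-1)/2\rfloor$ hyperbolic planes. Two primitive $l$-tuples with the same Gram matrix are equivalent under $O(M_\fp)$, and under $\Spin(M_\fp)$ if $n\ge2l+2$.
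\end{enumerate}
\end{fact}

We also use a consequence of the implicit function theorem. If two tuples in $U_s$ have the same Gram matrix and are close to a fixed frame, then they differ by an element of $\Spin(U_s)$ close to $1$.

The next two lemmas are forms of the classical theory of spinor genera \cite{Kn1}.

\begin{lemma}\label{lem:move}
Let $y,y'$ be frames in $U$. Suppose that $Y=y^\perp$ has dimension at least $3$ and is indefinite at $s_0$. If an open set $\Omega\subset\Spin(U)(\A)$ contains an element $g$ with $gy=y'$, then it contains a rational element with this property.
\end{lemma}

\begin{proof}
Choose $\gamma\in SO(U)$ with $\gamma y=y'$. If $Y$ is definite at $s$, then $s\neq s_0$ and $\gamma^{-1}g_s\in SO(Y_s)$, so $\theta(\gamma)$ is positive at $s$. After multiplying $\gamma$ by an element of $SO(Y)$, we may therefore lift it to $\Spin(U)(F)$. The open set $\gamma^{-1}\Omega\cap\Spin(Y)(\A)$ contains $\gamma^{-1}g$, so it contains a rational point.
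\end{proof}

\begin{lemma}\label{lem:rep}
Let $U$ be indefinite at $s_0$, let $M\subset U$ be a lattice, and let $\cG$ be a nonsingular symmetric $l\times l$ matrix over $F$. For every place $s$, let $u_s\in U_s^l$ have Gram matrix $\cG$, with $u_\fp\in M_\fp^l$ for almost all $\fp$.
\begin{enumerate}
\item If $\dim U\ge l+3$, then $(u_s)_{s\neq s_0}$ is an adelic limit of rational tuples with Gram matrix $\cG$.
\item Let $\dim U=3$ and $l=1$. Suppose that $\cG$ has valuation $1$ at an odd prime $\fr$ where $M$ is unimodular. Then the same conclusion holds after moving $u_\fr$ by a suitable element of $SO(M_\fr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a rational tuple $u$ with Gram matrix $\cG$. Put $Y=u^\perp$, and write $u_s=g_su$, where $g=(g_s)$ is an adelic point of $SO(U)$ over all places.

It suffices to write $\theta(g)=\alpha\,\theta(t)$ with $\alpha\in F^\times$ and $t$ an adelic point of $SO(Y)$. Indeed, $\alpha$ is then positive wherever $U$ is definite, so $\alpha=\theta(\gamma)$ with $\gamma\in SO(U)$. The element $gt^{-1}\gamma^{-1}$ lifts to the spin group and maps $\gamma u$ to $(u_s)$, and we approximate it by Fact \ref{fact:qf} (1).

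In case (1), take $\alpha$ with the same signs as $\theta(g)$ at the real places. In case (2), the extension $F(\sqrt{-\det Y})$ is ramified at $\fr$. By class field theory, the ideles $\alpha\,\theta(t)$ form a subgroup of index $2$ which omits some unit at $\fr$. Multiplying $g_\fr$ on the left by an element of $SO(M_\fr)$ therefore brings $\theta(g)$ into this subgroup.
\end{proof}

\subsection{Generation of a congruence group}

\begin{theorem}\label{th:two}
Let $V$ be a nondegenerate quadratic space over a totally real field $F$, and let $(e,f)$ be a frame with $q(e)=q(f)\neq0$. Suppose that $e^\perp$ has index at least $2$ at $s_0$. Let $\Gamma_e$ and $\Gamma_f$ be congruence groups of $e^\perp$ and $f^\perp$. Then $E=\langle\Gamma_e,\Gamma_f\rangle$ contains a congruence group of $V$.
\end{theorem}

\begin{cor}\label{cor:nori}
Let $W\subset V$ be a nondegenerate hyperplane of index at least $2$ at some real place, and let $L\subset V$ be a lattice. A subgroup of $O(L)$ which contains a congruence group of $W$ either preserves $W$ or has finite index in $O(L)$.
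\end{cor}

\begin{proof}
Let $W=e^\perp$, and suppose that the orbit of $e$ contains $f\neq\pm e$. If $(e,f)$ is a frame, apply Theorem \ref{th:two}. Otherwise $f=\pm e+w$ with $w\in W$ isotropic and nonzero. By Zariski density, some $h$ in the congruence group of $W$ has $(w,hw)\neq0,-2q(e)$. Then $(f,hf)$ is a frame, and we apply the theorem to it.
\end{proof}

\subsection{Proof of Theorem \ref{th:two}}
Put $G=\Spin(V)$, $U=\langle e,f\rangle^\perp$, $\nu=q(e)$, and let $\rho$ be the inner product of $e$ and $f$. The space $U$ has dimension at least $3$ and is indefinite at $s_0$. For scalars $\alpha,\beta$, a vector $y$ with
\begin{equation}\label{eq:y}
q(y)=\nu,\qquad (y,e)=\alpha,\qquad (y,f)=\beta
\end{equation}
has a prescribed component in $\langle e,f\rangle$. The only condition on its component $y_U$ in $U$ is
$$
q(y_U)=N(\alpha,\beta):=\nu-\frac{\nu\alpha^2-2\rho\alpha\beta+\nu\beta^2}{\nu^2-\rho^2}.
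$$

After shrinking $\Gamma_e$, we may assume that its closure in $\Spin(e^\perp)(\A)$ is a product $\prod_s\cK_{e,s}$ of open subgroups, and that $\Gamma_e$ is the group of rational points of this product. We do the same for $f$.

Fix a lattice $L\subset V$. Call $\fp$ \emph{good} if it is odd, $L_\fp$ is unimodular and contains $e$ and $f$, the numbers $\nu$ and $\nu^2-\rho^2$ are units, $\cK_{e,\fp}=\Spin(L_\fp\cap e^\perp)$ and $\cK_{f,\fp}=\Spin(L_\fp\cap f^\perp)$. Almost all primes are good. For a good $\fp$, Fact \ref{fact:qf} (3) gives the following.

\begin{quote}
$(*)$ For all $\alpha,\beta\in\fo_\fp$ there is $y\in L_\fp$ satisfying \eqref{eq:y} with $y_U$ primitive. Any such $y$ is $\cK_{e,\fp}$-equivalent to every $z\in L_\fp$ with $q(z)=\nu$, $(z,e)=\alpha$ and $z\not\equiv\pm e\bmod\fp$. The same holds with $f,\beta$ in place of $e,\alpha$.
\end{quote}
Indeed, $z\not\equiv\pm e$ means that the component of $z$ in $e^\perp$ is primitive. In particular, $\cK_{e,\fp}$ moves $f$ to a vector $\not\equiv\pm f$, and $\cK_{f,\fp}$ moves $e$ to a vector $\not\equiv\pm e$.

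\smallskip\noindent\emph{Step 1. The closure $\cK$ of $E$ in $G(\A)$ is open.}
It is the product of the closed groups $\cK_s$ generated by $\cK_{e,s}$ and $\cK_{f,s}$. Each $\cK_s$ is open, because $\so(e^\perp)$ and $\so(f^\perp)$ generate $\so(V)$. For real $s$ it equals the connected group $G(F_s)$. For good $\fp$, it follows from $(*)$ that $\cK_\fp$ is transitive on the vectors of $L_\fp$ with $q=\nu$. Since $\cK_\fp$ contains the stabilizer of $e$, it equals $\Spin(L_\fp)$.

\smallskip
Let $\gamma\in G(F)\cap\cK$. We shall show that $\gamma\in E$. By Step 1, $E$ is Zariski dense. So, after multiplying $\gamma$ on the left by an element of $E$, we may assume for $x=\gamma e$ that the tuples $(x,e)$, $(x,f)$, $(x,e,f)$ are frames and that $\beta=(x,f)$ satisfies $\beta^2\neq\rho^2$.

Let $S$ be a finite set of places other than $s_0$ which contains the other real places, the primes that are not good, and the primes at which $x\equiv\pm f$. The word \emph{close} refers to the places in $S$.

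\smallskip\noindent\emph{Step 2. There is $g\in E$, arbitrarily close to $\gamma$, such that $z=ge$ satisfies $z\not\equiv\pm e$ at every prime $\fp\notin S$, and $N((z,e),\beta)$ has valuation $1$ at some prime $\fr\notin S$.}

Choose $g_1\in E$ close to $\gamma$, and put $z_1=g_1e$. Then $z_1\ne\pm f$ and $(z_1,f)^2\neq\rho^2$. Let $T$ be the finite set of primes outside $S$ which divide $(z_1,f)^2-\rho^2$. For $\fp\in T$, choose $h_\fp\in\cK_{f,\fp}$ with $h_\fp z_1\not\equiv\pm e$.

The discriminant of the quadratic polynomial $N(\,\cdot\,,\beta)$ is a nonzero multiple of $\nu^2-\beta^2$, so it does not vanish. Hence this polynomial has a simple root modulo infinitely many primes. Take such a prime $\fr\notin S\cup T$ with $z_1\not\equiv\pm f$. By $(*)$ there is $h_\fr\in\cK_{f,\fr}$ such that $N((h_\fr z_1,e),\beta)$ has valuation $1$.

Choose $h\in\Gamma_f$ close to $1$ which approximates these local elements at $T\cup\{\fr\}$, and put $g=hg_1$. At a prime outside $S\cup T$ we have $(z,f)=(z_1,f)\not\equiv\pm\rho$, so $z\not\equiv\pm e$ there as well.

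\smallskip\noindent\emph{Step 3. With $\alpha=(z,e)$, there is a rational solution $y$ of \eqref{eq:y}, close to $x$, such that $y_U$ is primitive in $L_\fp$ for all $\fp\notin S$.}

The number $N=N(\alpha,\beta)$ is close to $q(x_U)\neq0$. For $s\in S$, a multiple of $x_U$ close to $x_U$ therefore represents $N$. At $s_0$ the indefinite space $U$ represents $N$. At $\fp\notin S$, it is represented primitively by $(*)$. Now apply Lemma \ref{lem:rep}, using the prime $\fr$ if $\dim U=3$. Primitivity is automatic at the primes not dividing $N$, and is an open condition at the finitely many others.

\smallskip\noindent\emph{Step 4.}
The components of $z$ and $y$ in $e^\perp$ have the same nonzero value of $q$. By $(*)$ they are $\cK_{e,\fp}$-equivalent for $\fp\notin S$. On $S$ both are close to the component of $x$, so they differ by an element close to $1$. The orthogonal complement in $e^\perp$ of either of them has dimension at least $3$ and is indefinite at $s_0$. Lemma \ref{lem:move} gives $h_e\in\Gamma_e$, close to $1$, with $h_ez=y$. In the same way there is $h_f\in\Gamma_f$, close to $1$, with $h_fy=x$.

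The element $\gamma^{-1}h_fh_eg$ fixes $e$. It is close to $1$ on $S$, and lies in $\Spin(L_\fp)$ for $\fp\notin S$. Hence it belongs to $\Gamma_e$, and $\gamma\in E$. \qed

\section{Extension of the field of definition}\label{sec:field}

\subsection{Adjoining one reflection}
Let $F/K$ be an extension of totally real fields of degree $d\geq2$, with basis $\omega_1,\dots,\omega_d$. Let $W$ be a nondegenerate quadratic space over $K$, of index at least $4d$ at a real place $s_0$ of $K$. In particular $\dim W\ge8d$. Let $V=(W\otimes F)\perp Fe$ with $q(e)\neq0$. We write $x\in V$ as
$$
x=\sum_i\omega_ix_i+\xi(x)e,\qquad \mathbf x=(x_1,\dots,x_d)\in W^d .
$$

\begin{theorem}\label{th:field}
Let $H$ be a congruence group of $W$. Let $v\in V$ be a vector such that $q(v)\neq0$, $\xi(v)=1$ and $\mathbf v$ is a frame. If $E=\langle H,R_v\rangle$ preserves a lattice in $V$, then $E$ contains a congruence group of $V$.
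\end{theorem}

The proof ends with an application of the following two theorems.

\begin{fact}\label{fact:csp}
Let $V$ be a nondegenerate quadratic space of dimension at least $9$ over a totally real field, of index at least $2$ at some real place. Let $\Lambda$ be a congruence group of $V$.
\begin{enumerate}
\item Every infinite normal subgroup of $\Lambda$ has finite index \cite[Chapter IV]{Mar}.
\item Every subgroup of finite index in $\Lambda$ contains a congruence group of $V$ \cite{Kn2}, \cite{PR}.
\end{enumerate}
\end{fact}

For $x,u\in V$, define matrices over $K$ by $\cG(x)=((x_i,x_j))$ and $C(x,u)=((x_i,u_j))$. For a matrix $C$ put $\langle C\rangle=\sum\omega_i\omega_jC_{ij}\in F$. For $\mu\in F$ define the matrix $[\mu]$ by $\mu\omega_j=\sum_i[\mu]_{ij}\omega_i$. Then $\langle C\,{}^t[\mu]\rangle=\mu\langle C\rangle$.

Let $u\in Hv$ and $C=C(x,u)$. Then $R_u\in E$, and $x'=R_ux=x-\mu u$ satisfies
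\begin{gather}
\mu=\frac{2(\langle C\rangle+\xi(x)q(e))}{q(v)},\qquad
\xi(x')=\xi(x)-\mu,\qquad \mathbf x'=\mathbf x-[\mu]\mathbf u,\label{eq:mu}\\
\cG(x')=\cG(x)-C\,{}^t[\mu]-[\mu]\,{}^tC+[\mu]\,\cG(v)\,{}^t[\mu].\label{eq:gram}
\end{gather}

\begin{lemma}\label{lem:lie}
The subalgebras $\so(W)$ and $R_v\,\so(W)R_v$ generate $\so(V)$ as a Lie algebra over $K$.
\end{lemma}

\begin{proof}
Over $\C$, the algebra $\so(V)$ becomes $\prod_\sigma\so(V^\sigma)$, where $\sigma$ runs over the $K$-embeddings of $F$. The generated subalgebra maps onto each factor, since it contains the stabilizers of two distinct nondegenerate hyperplanes.

The vectors $w^\sigma=\sum_i\sigma(\omega_i)v_i$ form a frame in $W\otimes\C$. Given $\sigma$, choose $X\in\so(W)\otimes\C$ which kills all of these vectors except $w^\sigma$. Then $R_vXR_v-X$ is nonzero and lies in the factor $\so(V^\sigma)$. This factor is simple, so it is contained in the generated subalgebra.
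\end{proof}

\begin{lemma}\label{lem:local}
Let $\fp$ be odd, let $M_\fp$ be unimodular of rank at least $8d$, and let $\mathbf y,\mathbf u'\in M_\fp^d$. Let $\Sigma$ be the saturation of the span of $\mathbf y$. For any symmetric matrix $\cG$ over $\fo_\fp$, there is $\mathbf u\in M_\fp^d$ with Gram matrix $\cG$ which has the same inner products with $\mathbf y$ as $\mathbf u'$ has, and which is linearly independent modulo $\Sigma+\fp M_\fp$.
\end{lemma}

\begin{proof}
The tuples $\mathbf y$ and $\mathbf u'$ lie in a unimodular sublattice of rank at most $4d$. Its orthogonal complement contains $d$ orthogonal hyperbolic planes. So the complement contains a primitive $d$-tuple $\mathbf f$ with any prescribed integral Gram matrix. Take $\mathbf u=\mathbf u'+\mathbf f$.
\end{proof}

\subsection{Proof of Theorem \ref{th:field}}
By Lemma \ref{lem:lie}, the orbit $Ev$ is Zariski dense in the quadric $q=q(v)$, regarded as a variety over $K$. Choose $x^0\in Ev$ and put $z^0=R_vx^0=x^0-\mu_0v$. We choose $x^0$ so that $\mu_0\neq0$ and $\mathbf x^0$, $\mathbf z^0$, $(\mathbf x^0,\mathbf v)$ are frames. Then $(\mathbf z^0,\mathbf v)$ is also a frame. All vectors of $V$ considered below lie on this quadric.

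Fix a lattice $M\subset W$. Let $S$ be a finite set of places of $K$ other than $s_0$, containing the other real places, such that for every prime $\fp\notin S$:
\begin{itemize}
\item $\fp$ is odd, $M_\fp$ is unimodular, and the local factor of $H$ is $\Spin(M_\fp)$;
\item the $\omega_i$ form a basis of $\mathcal O_F\otimes\fo_\fp$;
\item $\mathbf v$, $\mathbf x^0$, $\xi(x^0)$ are integral, and $q(v)$, $q(e)$, $\mu_0$, $\det\cG(v)$, $\det\cG(x^0)$ are units.
\end{itemize}
The word \emph{close} refers to the places in $S$, and \emph{integral} to the primes outside $S$. The group $E$ preserves integrality. We call an integral vector $x$ \emph{primitive} if $\mathbf x$ is primitive at all $\fp\notin S$. We need two statements.

\smallskip\noindent
(A) \emph{Two primitive vectors with the same $\xi$ and $\cG$, which are both close enough to $v$ or both close enough to $z^0$, lie in one $H$-orbit.}

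This follows from Fact \ref{fact:qf} (3) and Lemma \ref{lem:move}.

\smallskip\noindent
(B) \emph{Let $y$ be integral and close to $x^0$ or to $z^0$. Let $T$ be a finite set of primes outside $S$ such that $\mathbf y$ is primitive outside $S\cup T$. Let $C$ be an integral matrix close to $C(y,v)$. For $\fp\in T$, let $\mathbf u_\fp\in M_\fp^d$ have Gram matrix $\cG(v)$ and inner products $C$ with $\mathbf y$. Then there is $u\in Hv$, close to $v$, such that $C(y,u)=C$, $\mathbf u\equiv\mathbf u_\fp\bmod\fp$ for $\fp\in T$, and the $2d$-tuple $(\mathbf y,\mathbf u)$ is primitive outside $S\cup T$.}

To prove this, we first find a local tuple $\mathbf u_s$ with Gram matrix $\cG(v)$ and inner products $C$ at each remaining place.
\begin{itemize}
\item For $s\in S$, the implicit function theorem gives one close to $\mathbf v$.
\item At $s_0$ one exists because $\mathbf y^\perp$ has index at least $3d$.
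\item For $\fp\notin S\cup T$, some integral tuple has inner products $C$ with the primitive tuple $\mathbf y$. Lemma \ref{lem:local} then gives $\mathbf u_\fp$ with $(\mathbf y,\mathbf u_\fp)$ primitive.
\end{itemize}
The components of $\mathbf u_s$ in the span of $\mathbf y$ are rational and determined by $C$. The components in $\mathbf y^\perp$ have a rational Gram matrix, which is nonsingular by closeness. We approximate them by Lemma \ref{lem:rep} (1). The primitivity of $(\mathbf y,\mathbf u)$ is automatic except at the finitely many primes dividing its Gram determinant, and there it is an open condition. Finally $u=\sum\omega_iu_i+e$ lies in $Hv$ by (A). This proves (B).

\smallskip\noindent\emph{Step 1. There is a congruence group $\Lambda$ of $V$ such that every $x\in\Lambda x^0$ is $E$-equivalent to integral vectors arbitrarily close to $z^0$.}

Consider the closure of $\langle H,R_vHR_v\rangle$ in $\prod_{s\in S}\Spin(V)(F\otimes_KK_s)$. For each $s\in S$, it contains an open subgroup of $\Spin(W)(K_s)$ and the conjugate of this subgroup by $R_v$. By Lemma \ref{lem:lie} the closure is open. In particular it contains the connected archimedean factors. Take for $\Lambda$ a congruence group which lies in this closure and preserves integrality.

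\smallskip\noindent\emph{Step 2. Every $x\in\Lambda x^0$ is $E$-equivalent to primitive vectors arbitrarily close to $x^0$.}

Take $y\in Ex$ close to $z^0$. Let $T$ be the finite set of primes outside $S$ at which $\mathbf y$ is not primitive, and let $\fp\in T$. Write $y=y_W+\xi(y)e$. Since $q(y)$ is a unit, $y_W$ and $\xi(y)$ do not vanish simultaneously modulo any prime of $F$ above $\fp$. Hence there is $u'\in M_\fp\otimes\mathcal O_F$ such that $(y_W,u')+\xi(y)q(e)$ is a unit.

Lemma \ref{lem:local} now gives a tuple $\mathbf u_\fp$ with Gram matrix $\cG(v)$ and with two further properties: the coefficient $\mu$ of \eqref{eq:mu} for $y$ is a unit, and $\mathbf u_\fp$ is independent modulo $\Sigma+\fp M_\fp$. Both properties depend only on $\mathbf u_\fp\bmod\fp$. Together they imply that $\mathbf y-[\mu]\mathbf u_\fp$ is primitive.

We have $\mathbf u_\fp\in\Spin(M_\fp)\mathbf v$. Choose $h\in H$ close to $1$ with $h\mathbf v\equiv\mathbf u_\fp$ for all $\fp\in T$. Apply (B) with $C=C(y,hv)$ and the local tuples $h\mathbf v$. The resulting vector $R_uy$ is close to $R_vz^0=x^0$. It is primitive at $T$ by the choice of $\mathbf u_\fp$, and at the other primes because $(\mathbf y,\mathbf u)$ is primitive there.

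\smallskip\noindent\emph{Step 3. A primitive vector $x$ close enough to $x^0$ lies in $Ex^0$.}

We first find a primitive $z\in Ex^0$, close to $z^0$, with $\xi(z)=\xi(x)-\mu_0$. Put $C_0=C(x^0,v)$, and write
$$
\tfrac12q(v)\,(\xi(x^0)-\xi(x))=\sum_i\delta_i\omega_i,\qquad 1=\sum_j\eta_j\omega_j .
$$
The matrix $C'=C_0+(\delta_i\eta_j)$ is integral and close to $C_0$. By (B) with $T=\emptyset$, there is $u'\in Hv$ with $C(x^0,u')=C'$. By \eqref{eq:mu}, the vector $z=R_{u'}x^0$ has the required properties.

Next let $A_0$ be the antisymmetric part of $C_0\,{}^t[\mu_0]$, and define $C$ by
$$
C\,{}^t[\mu_0]=\tfrac12\bigl(\cG(x)-\cG(z)+[\mu_0]\,\cG(v)\,{}^t[\mu_0]\bigr)+A_0 .
$$
The matrix $C$ is integral, since $2\mu_0$ is a unit outside $S$. For the pair $(x^0,z^0)$ this formula gives $C_0$ by \eqref{eq:gram}, so $C$ is close to $C_0$. Apply $\langle\ \rangle$ to both sides, and use $q(x)=q(z)$ and $\xi(z)=\xi(x)-\mu_0$. We obtain
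$$
\mu_0\langle C\rangle=\tfrac12\bigl(q(e)(\mu_0^2-2\mu_0\xi(x))+\mu_0^2(q(v)-q(e))\bigr),
$$
that is, $2(\langle C\rangle+\xi(x)q(e))=\mu_0q(v)$.

Take $u\in Hv$ with $C(x,u)=C$ as in (B). By \eqref{eq:mu} and \eqref{eq:gram}, the vector $R_ux$ has the same $\xi$ and $\cG$ as $z$. It is primitive and close to $z^0$. By (A) it lies in $Hz$, and so $x\in Ex^0$.

\smallskip\noindent\emph{Step 4.}
We have shown that $\Lambda x^0\subset Ev$. Hence $E$ contains the group $N$ generated by the reflections $R_x$ with $x\in\Lambda x^0$. This group is infinite and is normalized by $\Lambda$. It preserves a lattice, so $N\cap\Lambda$ has finite index in $N$. Thus $N\cap\Lambda$ is an infinite normal subgroup of $\Lambda$, and Fact \ref{fact:csp} completes the proof. \qed

\subsection{Proof of Theorem \ref{th:crit}}

\begin{lemma}\label{lem:dense}
Let $V$ be a nondegenerate complex quadratic space, and let $\Gamma\subset O(V)$ be an irreducible group generated by reflections. If its Zariski closure contains $SO(W)$ for a nondegenerate subspace $W$ with $\dim W\geq3$, then the closure is $O(V)$.
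\end{lemma}

\begin{proof}
Let $\mathfrak m\subset\so(V)=\wedge^2V$ be the Lie algebra of the closure, and take $W$ maximal. The subspace $Z=\{e\in W^\perp\mid W\wedge e\subset\mathfrak m\}$ is totally isotropic, by maximality.

Let $v=w+e$ be a root, with $w\in W$ and $e\in W^\perp$. If $w=0$, then $R_v$ preserves $W$ and $Z$. If $w\neq0$, choose $X\in\wedge^2W$ with $Xw\neq0$. The element $R_vXR_v-X$ of $\mathfrak m$ is a nonzero multiple of $Xw\wedge v$, so $Xw\wedge e\in\mathfrak m$. Since $W$ is irreducible under $\wedge^2W$, we get $e\in Z$, and so $v\in W+Z$.

In both cases $R_v$ preserves $W+Z$. Therefore $Z=W^\perp$. This space is both nondegenerate and totally isotropic, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
By Lemma \ref{lem:dense}, $\Gamma$ is Zariski dense in $O(V^\sigma)$ for each embedding $\sigma$ of $F$.

Let $d=1$. By density there is a root $v=w+e$, with $w\in W$ and $e\in W^\perp$, such that $q(w)q(e)\neq0$. The vectors $e$ and $f=R_ve$ form a frame in $V'=W\perp Fe$. The group $\Gamma$ contains congruence groups of the hyperplanes $W$ and $R_vW$ of $V'$. By Theorem \ref{th:two} it contains a congruence group of $V'$. We repeat this until we reach $V$.

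Let $d>1$, so that $\dim V>8$. We claim that the Zariski closure of $\Gamma$ in $\prod_\sigma O(V^\sigma)$, where $\sigma$ runs over the $K$-embeddings of $F$, contains the identity component. Otherwise Goursat's lemma gives a $\Gamma$-equivariant isomorphism $\so(V^\sigma)\simeq\so(V^{\sigma'})$ with $\sigma\neq\sigma'$. It is induced by an isometry, which carries $\gamma^\sigma$ to $\pm\gamma^{\sigma'}$ for each $\gamma\in\Gamma$. For a reflection the sign is $+$, and hence it is $+$ for every $\gamma$. Then $\sigma$ and $\sigma'$ agree on all traces, which is a contradiction.

By the claim there is a root $v=\sum\omega_iv_i+e$, with $v_i\in W$ and $e\in(FW)^\perp$, such that $\mathbf v$ is a frame and $q(e)\neq0$. By Theorem \ref{th:field}, $\Gamma$ contains a congruence group of the $F$-space $FW\perp Fe$. If this space is not $V$, we finish by the case $d=1$.
\end{proof}

\section{Arithmeticity of the monodromy group}\label{sec:hg}

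\subsection{Proof of Main Theorem}

\begin{proposition}\label{prop:blocks}
Assume \eqref{eq:nonint} and \eqref{eq:orth}. There are quadratic spaces $V_2\subset\dots\subset V_m$, where $V_j$ has dimension $2^j$ over $F_j$, and groups $\Gamma_2\subset\dots\subset\Gamma_m$, where $\Gamma_j$ is generated by reflections in vectors of $V_j$, with the following properties.
\begin{enumerate}
\item The space $V=V_m$ is nondegenerate, and $\Gamma=\Gamma_m$ has finite index in the monodromy group.
\item If $V_j$ is nondegenerate, then $\Gamma_j$ is absolutely irreducible on $V_j$, preserves a lattice in it, and its traces generate $F_j$.
\item Let $j<m$, or let $j=m$ and $\tau_0=0$. Suppose that a real embedding sends each $\tau_k$ to $2\sin\psi_k$ with $|\psi_k|<\pi/2$. At the corresponding place, $V_j$ is isometric to the diagonal form whose entries are the $2^j$ numbers $\cos(\pm\psi_1\pm\dots\pm\psi_j)$.
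\item Under condition {\rm(i)}, $V_2$ is nondegenerate and $\Gamma_2$ contains a congruence group of $V_2$.
\end{enumerate}
\end{proposition}

The proof occupies \S\ref{ss:gram} and \S\ref{ss:block}. We first deduce the results of the introduction from it.

\begin{proof}[Proof of Theorem \ref{th:main}]
By (i), there is a real embedding with $|\psi_2|=5\pi/14$ and $|\psi_1|\in\{5\pi/14,\pi/6\}$. In both cases $|\psi_1|+|\psi_2|>\pi/2$. By (3), $V_2$ has signature $(2,2)$ at this place.

The points $\pm\psi_1\pm\psi_2$ divide the circle into arcs of length less than $\pi$. After any rotation, the cosine therefore takes both signs on these points. So for every $j$ as in (3) with $V_j$ nondegenerate, the index of $V_j$ at this place is at least $2^{j-2}$.

Let $j_1<\dots<j_l$ be the values of $j$ with $F_{j+1}\neq F_j$, and put $j_0=2$ and $j_{l+1}=m$. By (ii) we have $j_1>2$. Apply (3) to the identity embedding, for which $\psi_k=\pi(\frac12-c_k)$. The last condition in (ii) then says that $V_{j_i}$ is nondegenerate for $1\le i\le l$.

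We show by induction on $i$ that $\Gamma_{j_i}$ contains a congruence group of $V_{j_i}$. For $i=0$ this is (4). For the inductive step, apply Theorem \ref{th:crit} to $\Gamma_{j_{i+1}}$ with $W=V_{j_i}$ and $d=[F_{j_{i+1}}:F_{j_i}]$. For $i=0$ we have $d=1$, and the index of $W$ is $2$. For $i\geq1$ we have $d=[F_{j_i+1}:F_{j_i}]\le2^{j_i-4}$, so the index of $W$ is at least $2^{j_i-2}\geq4d$.

Thus $\Gamma$ contains a congruence group of $V$, and so has finite index in $O(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cocompact}]
The parameters satisfy \eqref{eq:orth} with $\tau_0=0$, and
$$\sum_k|\tfrac12-c_k|<\tfrac6{14}<\tfrac12 .$$
So all the numbers $\cos(\pm\psi_1\pm\dots\pm\psi_j)$ are positive for the identity embedding. By \eqref{eq:h} below this gives \eqref{eq:nonint}. It also gives the last condition in (ii).

We have $F_j=\Q(\cos\frac\pi7)$ for $j\le5$, and $F_j=\Q(\cos\frac{2^{5-j}\pi}7)$ for $j\geq5$. Hence $[F_{j+1}:F_j]=2\le2^{j-4}$ for $j\geq5$, and Theorem \ref{th:main} applies. The space $V$ is definite at one place, so it is anisotropic. By Godement's compactness criterion, $O(L)$ is cocompact. The bound on the real rank was obtained in the preceding proof.

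A given real abelian field lies in $\Q(\cos\frac{2\pi}N)$ for some $N\geq14$. Take $m$ with $2^{m-5}\geq N$, and replace $c_m$ by $\frac12-\frac1N$. The sum $\sum_k|\frac12-c_k|$ is still less than $\frac12$. Moreover $F_m=F_{m-1}(\cos\frac{2\pi}N)$ has degree at most $2^{m-5}$ over $F_{m-1}$. So the same argument applies.
\end{proof}

For $m=3$, the three real places have $|\psi_1|=|\psi_2|=|\psi_3|$ equal to $\pi/14$, $3\pi/14$ and $5\pi/14$. The signatures are $(8,0)$, $(6,2)$ and $(6,2)$, which gives the example in the introduction.

\subsection{Inner products of vanishing cycles}\label{ss:gram}

\begin{proof}[Proof of Proposition \ref{prop:blocks} (1)--(3)]
Identify $I$ with the sign vector $\e\in\{\pm1\}^m$ such that $\e_k=1$ exactly for $k\in I$, and put $\phi_k=\pi(\frac12-c_k)$. By \eqref{eq:orth} we have $\pi(a+b-2c_I)=\sum_k\e_k\phi_k-\pi|I|$. Hence
\begin{equation}\label{eq:h}
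-2h_I=\cos\Bigl(\sum_k\e_k\phi_k\Bigr)-(-1)^{|I|}\,\frac{\tau_0}2=:\tilde h_\e .
\end{equation}
These numbers are nonzero exactly when $a-c_I$ and $b-c_I$ are never integers. The last condition in \eqref{eq:orth} gives $\tilde h_{-\e}=\tilde h_\e$. Therefore
$$
(y,y')=\frac{2}{2^m\prod_k\sin\pi c_k}\sum_\e\tilde h_\e\,y_\e\,\overline{y'_\e}
$$
is a nondegenerate real symmetric form on the real subspace defined by $y_{-\e}=\overline{y_\e}$. For $n\in\Z^m$, this subspace contains the vector
$$
v_n=\Bigl(\exp\bigl(-\pi i\textstyle\sum_k\e_kn_kc_k\bigr)\Bigr)_\e .
$$
Let $e_k$ be the $k$-th unit vector of $\Z^m$. We have $v_{n+2e_k}=\tau_kv_{n+e_k}-v_n$, and the $v_n$ with $n\in\{0,1\}^m$ form a basis.

Put $u_k(l)=\sin(l\pi c_k)/\sin\pi c_k$. Summing over each $\e_k$ separately gives $(v_n,v_{n'})=g(n-n')$, where
\begin{equation}\label{eq:g}
g(n)=\prod_ku_k(1+n_k)+\prod_ku_k(1-n_k)-i^m\tau_0\prod_ku_k(n_k).
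\end{equation}
In particular
\begin{equation}\label{eq:values}
\begin{gathered}
g(0)=2,\quad g(e_k)=\tau_k,\quad g(e_1+e_2)=\tau_1\tau_2,\quad g(e_1-e_2)=0,\\
g(1,\dots,1)=\tau_1\cdots\tau_m-i^m\tau_0 .
\end{gathered}
\end{equation}

(1) Since $\lambda=-1$, the map $M_0$ is the reflection in $v_0$. The map $M_k$ sends $v_n$ to $e^{-\pi ic_k}v_{n+e_k}$ and preserves the Hermitian form above. So the group $\Gamma_m$ generated by all the reflections $R_{v_n}$ is normal in the monodromy group. The quotient is generated by commuting elements of finite order, so it is finite.

For $j<m$, let $\Gamma_j$ be generated by the $R_{v_n}$ with $n\in\{0,1\}^j\times\{0\}^{m-j}$. Put $\tau^n=\prod_{k\geq1}\tau_k^{n_k}$, which is nonzero. For $j\le m$, let $V_j$ be the $F_j$-span of the vectors $\tau^nv_n$ with $n\in\{0,1\}^j\times\{0\}^{m-j}$. By the recurrence, $V_m$ contains every $\tau^nv_n$.

We have $u_k(l)\in\tau_k^{l-1}\Q(\tau_k^2)$, and the last term of \eqref{eq:g} vanishes when $n_m=0$. Hence the form is $F_j$-valued on $V_j$, and $\Gamma_j$ preserves $V_j$.

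(2) The roots $v_n$ of $\Gamma_j$ span $V_j\otimes\C$. Their graph of non-orthogonality is connected, because $g(e_k)\neq0$. This gives absolute irreducibility.

The numbers $g(n)$ are algebraic integers. So $\Gamma_j$ preserves the finitely generated module spanned by these roots over the integers of $\Q(\tau_0,\dots,\tau_m)$. The intersection of this module with $V_j$ is an invariant lattice.

For roots $r_1,\dots,r_l$ with $q(r_i)=2$, we have
$$\tr\,(1-R_{r_1})\cdots(1-R_{r_l})=(r_1,r_2)(r_2,r_3)\cdots(r_l,r_1).$$
By \eqref{eq:values}, these products include $\tau_k^2$ for $k\le j$. If $j=m$, they also include $\tau_1\cdots\tau_m\,g(1,\dots,1)$. So the traces generate $F_j$.

(3) In these cases the Gram matrix of the $2^j$ basis vectors $v_n$ is given by \eqref{eq:g} for $j$ variables with $\tau_0=0$. Its entries are polynomials in $\tau_1,\dots,\tau_j$ with integer coefficients. The embedding therefore transforms it into the same matrix for the real parameters $\phi_k=\psi_k$. By the definition of the form, this matrix is congruent, as a Hermitian matrix, to a positive multiple of the diagonal matrix with entries $\cos(\sum\e_k\psi_k)$. Rescaling the basis by the real numbers $\tau^n$ does not change the signature.
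\end{proof}

\subsection{The block of rank four}\label{ss:block}
Let $K=\Q(\cos\frac\pi7)$, and let $s_0$ be the identity embedding.

\begin{fact}[{\cite{Ta}, \cite[\S4.4]{El}}]
Let $\mathcal B$ be the quaternion algebra over $K$ which is ramified exactly at the two real places other than $s_0$. Let $\mathcal O^1$ be the group of elements of reduced norm $1$ in a maximal order of $\mathcal B$. Then $\mathcal O^1/\{\pm1\}$ is the Fuchsian triangle group of signature $(2,3,7)$.
\end{fact}

\begin{lemma}\label{lem:triangle}
For $l=3$ and $l=7$, there is a subgroup $\Delta\subset\mathcal O^1$ containing $-1$ such that $\Delta/\{\pm1\}$ is the triangle group $(2,l,7)$, and the commutator subgroup $\Delta'$ contains the principal congruence subgroup of level $2$.
\end{lemma}

\begin{proof}
We first note that $-1\in\Delta'$ for any $\Delta\ni-1$ with this image. Lift the generators of orders $l$ and $7$ to elements of odd order. Their product has square $-1$. Hence the class of $-1$ in $\Delta/\Delta'$ has odd order, and is trivial.

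For $l=3$, take $\Delta=\mathcal O^1$; the group $(2,3,7)$ is perfect.

For $l=7$, note that $2$ is inert in $K$, and that $\mathcal O^1$ maps onto $SL_2(\mathbb F_8)$ by strong approximation. Let $\Delta$ be the stabilizer of a point of $\mathbb P^1(\mathbb F_8)$, which has index $9$. The elements of orders $2,3,7$ in $SL_2(\mathbb F_8)$ have $1,0,2$ fixed points respectively. By the Riemann--Hurwitz formula, $\Delta/\{\pm1\}$ has genus $0$ and signature $(2,7,7)$. Its abelianization has order $7$, so it coincides with the quotient $\mathbb F_8^\times$ of the Borel subgroup. Thus $\Delta'$ is the inverse image of the unipotent subgroup.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blocks} (4)]
By (i), we can identify $F_2$ with $K$ so that $\tau_2=\pm2\cos\frac\pi7$ and $\tau_1=\pm2\cos\frac\pi l$, where $l=3$ or $7$. The group $\Delta$ of Lemma \ref{lem:triangle} has generators $A,B$ with
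$$
\tr A=\tau_1,\qquad \tr B=\tau_2,\qquad \tr AB^{-1}=0 .
$$
It follows that $\tr AB=\tau_1\tau_2$.

Equip $\mathcal B$ with the form $\tr(x\bar y)$. By \eqref{eq:values}, its basis $1,A,B,AB$ has the same Gram matrix as $v_0,v_{e_1},v_{e_2},v_{e_1+e_2}$. So $V_2$ is isometric to $\mathcal B$. Its spin group is $\mathcal B^1\times\mathcal B^1$, acting by $x\mapsto g_1xg_2^{-1}$.

The reflection in an element $g$ of norm $1$ is $x\mapsto-g\bar xg$. Hence $R_gR_1$ is the image of $(g,g^{-1})$. Let $D\subset\Delta\times\Delta$ be generated by the pairs $(g,g^{-1})$ with $g=A,B,AB$. It maps into $\Gamma_2$, and it projects onto $\Delta$ in each factor. Moreover $D$ contains
$$
(1,A^{-1}B^{-1}AB)\qquad\text{and}\qquad(BAB^{-1}A^{-1},1).
$$
Each of these two commutators generates $\Delta'$ as a normal subgroup of $\Delta$. Therefore $D\supset\Delta'\times\Delta'$, which contains a congruence group of $V_2$ by Lemma \ref{lem:triangle}.
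\end{proof}

\end{document}
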